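\documentclass{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\allowdisplaybreaks[3]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HP}{\mathbb{P}}
\newcommand{\Ta}{\mathbf{T}^3_a}
\newcommand{\Za}{\mathbf{Z}^3_a}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\tpsi}{\widetilde{\psi}}
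\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Blow-up for the resonant equation of rotating fluids]
{Finite-time blow-up for the resonant equation of rotating ideal fluids in the cube and in every rational periodic domain}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
As the speed of rotation tends to infinity, the three-dimensional Euler equations in a periodic box converge to a resonant equation.
Babin, Mahalov and Nicolaenko (1997) solved it globally for almost every box, namely when no three waves resonate, and deduced long time regularity for rapidly rotating ideal fluids.
The cube is not such a box.
There Kishimoto and Yoneda (2018) obtained global regularity with dissipation $(-\Delta)^\alpha$, $\alpha>3/4$, and the inviscid problem was left open.
We show that the inviscid resonant equation has a smooth solution whose enstrophy blows up in finite time, in the cube and in every box whose squared aspect ratios are rational.
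Consequently, for one fixed smooth initial velocity, the enstrophy of the rotating Euler flow exceeds any given bound before a fixed time, as soon as the rotation is fast enough.
The main ingredient is an infinite self-similar family of exactly resonant triads, which we construct from rational points on an elliptic curve and on a Ch\^atelet surface.
\end{abstract}

\keywords{Euler equations, Coriolis force, resonant equation, finite-time blow-up, elliptic curve, Ch\^atelet surface}

\subjclass[2020]{76U05, 35Q31, 35B44, 14G12}

\maketitle

\section{Introduction}

We study an incompressible fluid in a frame rotating about $e_3=(0,0,1)$:
\begin{equation}\label{NSC}
\begin{gathered}
\partial_tu+(u\cdot\nabla)u+\Om e_3\times u+\nu(-\Delta)^\alpha u=-\nabla p\quad\text{in}\quad\Ta,\\
\nabla\cdot u=0,\qquad u|_{t=0}=u_0.
\end{gathered}
\end{equation}
Here $\Ta:=[0,2\pi a_1)\times[0,2\pi a_2)\times[0,2\pi a_3)$ is a periodic box, $\Om\in\R$ is the Coriolis parameter, $\nu\ge0$ and $0<\alpha\le1$.
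Our main concern is the Euler case $\nu=0$.
Following \cite{KY}, we call $\Ta$ \emph{rational} if $a_2^2/a_1^2,\,a_3^2/a_1^2\in\Q$.
The basic example is the cube $\mathbb T^3=[0,2\pi)^3$.
Wave vectors belong to $\Za:=a_1^{-1}\Z\times a_2^{-1}\Z\times a_3^{-1}\Z$, and all velocity fields are real-valued, divergence-free and mean-zero.

Let $\HP$ be the Helmholtz--Leray projection and $\cL(\tau)=\exp(-\tau\HP(e_3\times\cdot\,))$ the Poincar\'e propagator, which is unitary on every $H^s$.
The field $v(t):=\cL(-\Om t)u(t)$ satisfies
\begin{equation}\label{filtered}
\begin{gathered}
\partial_tv+\nu(-\Delta)^\alpha v+B(\Om t;v,v)=0,\\
B(\tau;f,g):=\cL(-\tau)\HP\big(\cL(\tau)f\cdot\nabla\big)\cL(\tau)g.
\end{gathered}
\end{equation}
As $|\Om|\to\infty$ only the average $B_R:=\lim_{T\to\infty}\frac1T\int_0^TB(\tau;\cdot,\cdot)\,d\tau$ survives.
For $\nu=0$ the limit is the \emph{resonant equation}
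\begin{equation}\label{limit}
\partial_tU+B_R(U,U)=0,\qquad U|_{t=0}=u_0.
\end{equation}

The question is whether fast rotation keeps an ideal fluid regular for a long time.
In $\R^3$ it does, because inertial waves disperse; see Koh, Lee and Takada \cite{KLT}, and Guo, Pausader and Widmayer \cite{GPW} for global axisymmetric solutions.
In a periodic box the answer depends on \eqref{limit}, and hence on the solutions of
\begin{equation}\label{res}
\pm\frac{k_3}{|k|}\pm\frac{m_3}{|m|}=\frac{k_3+m_3}{|k+m|},\qquad k,m\in\Za,\quad k_3m_3(k_3+m_3)\ne0.
\end{equation}
When there are none, \eqref{limit} reduces to the 2D Euler equations and a linear system.
This gives the following result of Babin, Mahalov and Nicolaenko, which we state for smooth data.

\begin{thm}[\cite{BMN1}]\label{thm:BMN}
Suppose that \eqref{res} has no solution, as is the case for almost every $a$.
Let $\nu=0$, $u_0\in C^\infty(\Ta)$ and $T>0$.
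Then there are $\Om_0$ and $M$ such that for all $|\Om|\ge\Om_0$ the solution of \eqref{NSC} is smooth on $[0,T]$ and satisfies $\sup_{0\le t\le T}\|u(t)\|_{H^1}\le M$.
\end{thm}

In resonant domains, the known positive results need viscosity.
For $\nu>0$ and $\alpha=1$, global regularity under fast rotation holds in every box \cite{BMN2}.
Kishimoto and Yoneda \cite{KY} counted the solutions of \eqref{res} in the cube, and more generally in rational domains.
They lowered the exponent to $\alpha>3/4$ and obtained a global $H^1$ bound that is polynomial in $\nu^{-1}$.
They record the inviscid problem in resonant domains as open, and they doubt that global regularity holds in general.
The reason is the work of Golse, Mahalov and Nicolaenko \cite{GMN}, who found large bursts of enstrophy for one or two resonant triads in specially chosen cylinders.
A finite system of triads conserves energy and cannot blow up, and \cite{GMN} raises the question of blow-up for infinite systems.

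We now state the main theorem.

\begin{thm}\label{main}
Let $\Ta$ be any rational domain, for instance the cube $\mathbb T^3$.
There exist $u_0\in C^\infty(\Ta)$ and $T_*\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] The resonant equation \eqref{limit} has a unique smooth solution $U$ on $[0,T_*)$, and
\[ \lim_{t\uparrow T_*}\|U(t)\|_{H^1}=\infty. \]
\item[(ii)] Let $\alpha\in(0,1]$. For every $M>0$ there are $T\in(0,T_*)$ and $\Om_0,\nu_0>0$ such that, whenever $|\Om|\ge\Om_0$ and $0\le\nu\le\nu_0$, the solution of \eqref{NSC} is smooth on $[0,T]$ and
\[ \|u(T)\|_{H^1}\ge M. \]
\end{enumerate}
\end{thm}

\begin{rem}
By (ii), the conclusion of Theorem~\ref{thm:BMN} is false in every rational domain.
Also, the $H^1$ bounds of \cite{BMN2,KY} cannot be made independent of $\nu$ there, even for a single smooth datum on a bounded time interval.
After rescaling time, (ii) says that for $\Om=1$ and $\nu=0$ the flow with datum $\e u_0$ multiplies its $H^1$ norm by $M$ before time $T_*/\e$, for any given $M$ and all small $\e$.
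\end{rem}

\begin{rem}
We do not claim that \eqref{NSC} forms a singularity at a finite value of $\Om$.
Nor do we treat the resonant equation with fixed $\nu>0$ and $\alpha\le3/4$.
Singularities of the Euler equations without rotation were recently constructed in \cite{O,ABC}.
Those results do not apply to \eqref{limit}, which retains only the exactly resonant interactions and is globally regular for almost every $a$.
\end{rem}

We next describe the proof.
For $k\in\R^3\setminus\{0\}$ put
\[ \om(k):=\frac{|k_3|}{|k|},\qquad \ka(k):=\sgn(k_3)|k|. \]
A \emph{triad} $(K;X,Y)$ consists of three vectors with nonzero third components such that
\[ X+Y=K,\qquad \om(X)+\om(Y)=\om(K). \]
The order of $X$ and $Y$ is immaterial.
The \emph{strength} of the triad is
\begin{equation}\label{strength}
\ga:=\frac{\sqrt{\om(X)\om(Y)}}{2\sqrt2\,\om(K)}\,\big|\ka(X)-\ka(Y)\big|\,\big|\ka(K)+\ka(X)+\ka(Y)\big|\,\frac{|X\times Y|}{|K||X||Y|}.
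\end{equation}

\begin{defn}
A \emph{ladder} is a family $\cS\subset\Za$ of pairwise distinct vectors, the \emph{pumps} $\pm K_j$ and the \emph{daughters} $X_{j,1},X_{j,2},Y_{j,1},Y_{j,2}$ ($j\ge0$), such that
\begin{equation}\label{stage}
\begin{gathered}
(K_j;X_{j,1},Y_{j,1}),\qquad(-K_j;X_{j,2},Y_{j,2}),\\
(K_{j+1};X_{j,1},Y_{j,2}),\qquad(-K_{j+1};X_{j,2},Y_{j,1})
\end{gathered}
\end{equation}
are triads.
These four triads form \emph{stage} $j$, and their strengths are denoted by $\ga_{j,1},\dots,\ga_{j,4}$ in this order.
The ladder is \emph{closed} if every triad with two members in $\cS$ is one of the triads \eqref{stage}.
\end{defn}

Thus $K_j$ and $-K_j$ each decay into two daughters, and the daughters recombine crosswise into $\pm K_{j+1}$.
In Section~\ref{sec:reduction} we show that a closed ladder carries an invariant subspace of \eqref{limit}.
On it the equation becomes the following system for $x_j,y_j,z_j\in\R^2$:
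\begin{equation}\label{ODE}
\begin{gathered}
\dot x_j=M_jy_j,\quad \dot y_j=M_j^{\top}x_j,\qquad
M_j:=\begin{pmatrix}\ga_{j,1}z_{j,1}&-\ga_{j,3}z_{j+1,1}\\-\ga_{j,4}z_{j+1,2}&\ga_{j,2}z_{j,2}\end{pmatrix},\\
\dot z_{j,1}=\ga_{j-1,3}\,x_{j-1,1}y_{j-1,2}-\ga_{j,1}\,x_{j,1}y_{j,1},\\
\dot z_{j,2}=\ga_{j-1,4}\,x_{j-1,2}y_{j-1,1}-\ga_{j,2}\,x_{j,2}y_{j,2}.
\end{gathered}
\end{equation}
Terms with index $-1$ are absent.
We say that the strengths are \emph{$\eta$-admissible} if there are $\Ga_j,\Ga_j'>0$ such that
\begin{equation}\label{adm1}
\Big|\frac{\ga_{j,i}}{\Ga_j}-1\Big|\le\eta,\qquad\Big|\frac{\ga_{j,i+2}}{\Ga_j'}-1\Big|\le\eta\qquad(j\ge0,\ i=1,2),
\end{equation}
and such that $\theta_j:=(\Ga_j/\Ga_j')^2$ and $g_j:=\Ga_{j+1}/\Ga_j'$ satisfy
\begin{equation}\label{adm2}
\theta_j\le\eta,\quad g_j=\tfrac1{\sqrt2}\quad(j\text{ even});\qquad\quad\theta_j=\tfrac14,\quad g_j=1\quad(j\text{ odd}).
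\end{equation}
The dynamical part of the proof, given in Section~\ref{sec:ODE}, is the following.

\begin{prop}\label{prop:ODE}
There is an absolute constant $\eta>0$ with the following property.
If the strengths are $\eta$-admissible, then there are times $0=T_{-1}<T_0<T_1<\cdots$ with a finite limit $T_*$, a constant $C$, and a solution of \eqref{ODE} on $[0,T_*]$ such that for all $j\ge0$
\begin{align}
|x_j(t)|+|y_j(t)|+|z_{j+1}(t)|&\le Ce^{-j^2},&&0\le t\le T_{j-1},\label{ODE-small}\\
\Ga_j|z_j(t)|&\ge\tfrac12\big(\tfrac43\big)^j,&&T_{j-1}\le t\le T_*.\label{ODE-large}
\end{align}
\end{prop}

The central difficulty is to find a ladder in a lattice that is prescribed in advance.
There are infinitely many Diophantine equations to solve, and no aspect ratio can be tuned.

\begin{lem}\label{lem:key}
Let $\Ta$ be rational and $\eta>0$.
There are a closed ladder in $\Za$ with $\eta$-admissible strengths and a constant $C$ such that $\Ga_j\le C|K_j|$ and all vectors of stage $j$ have length at most $C^{j+1}$.
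\end{lem}

We prove this in Section~\ref{sec:key}.
An algebraic identity gives single stages in which the lengths of the two pumps have a rational ratio $r$.
Repeating such a stage leaves the lattice, because denominators accumulate.
We therefore go up by a ratio $r_1$ and down by a ratio $r_2$, where $r_1/r_2$ is an integer.
Such pairs come from an elliptic curve of positive rank.
Placing both stages in the given lattice amounts to finding a rational point on a Ch\^atelet surface, and the freedom on the elliptic curve lets us remove the local obstructions.
Theorem~\ref{main} is deduced in Section~\ref{sec:conclusion}.
The results we quote from arithmetic geometry are stated in the Appendix.

Several ideas have precedents.
The reduction of a resonant system to a model on a closed set of frequencies goes back to \cite{CKSTT}.
Blow-up by successive amplification of very small high-frequency seeds appears in \cite{T,CM,P}.
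Elliptic curves were used to describe resonant triads of Rossby waves in \cite{BH,Ko}.

\bigskip
\section{The resonant equation on a closed ladder}\label{sec:reduction}

The computations in this section are standard for helical waves; cf.\ \cite{W}.
We include them because we need the exact strengths.

For $k\in\Za$ with $k_3\ne0$, choose a unit vector $\be(k)\in\mathbb C^3$ with $ik\times\be(k)=\ka(k)\be(k)$, and let $\Phi_k:=\be(k)e^{ik\cdot x}$.
Both $\Phi_k$ and $\overline{\Phi_k}$ are eigenfields of $\curl$ with eigenvalue $\ka(k)$.
Together they form an orthogonal basis of the divergence-free fields with zero vertical average.
Since $\curl(e_3\times u)=-\partial_3u$, we have
\[ \cL(\tau)\Phi_k=e^{i\om(k)\tau}\Phi_k, \]
while $\cL(\tau)$ fixes the fields that do not depend on $x_3$.
Note from \eqref{stage} that all pumps of a ladder have the same frequency $c:=\om(K_j)$.

\begin{lem}\label{lem:reduction}
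Let $\cS$ be a closed ladder.
The phases of the vectors $\be(k)$ can be chosen so that the following holds.
Given a solution of \eqref{ODE}, put
\begin{gather*}
\zeta_{K_j}=z_{j,1},\qquad\zeta_{-K_j}=z_{j,2},\\
\zeta_{X_{j,i}}=\sqrt{\om(X_{j,i})/c}\;x_{j,i},\qquad\zeta_{Y_{j,i}}=\sqrt{\om(Y_{j,i})/c}\;y_{j,i}.
\end{gather*}
If $\zeta_k$ decays faster than any power of $|k|$, uniformly on a time interval, then
\begin{equation}\label{ansatz}
U=\sum_{k\in\cS}\big(\zeta_k\Phi_k+\overline{\zeta_k\Phi_k}\big)
\end{equation}
is a smooth solution of \eqref{limit} on that interval.
\end{lem}

\begin{proof}
We first allow complex coefficients in \eqref{ansatz}.
For eigenfields $\Phi,\Psi$ of $\curl$ with eigenvalues $\ka,\ka'$,
\begin{equation}\label{curlid}
\HP\big[(\Phi\cdot\nabla)\Psi+(\Psi\cdot\nabla)\Phi\big]=(\ka-\ka')\,\HP(\Phi\times\Psi).
\end{equation}
After averaging, the pair $\Phi_X,\Phi_Y$ contributes only if $(X+Y;X,Y)$ is a triad, and then only along $\Phi_{X+Y}$.
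The pair $\Phi_K,\overline{\Phi_X}$ with $\om(K)>\om(X)$ contributes only if $(K;X,K-X)$ is a triad, and then only along $\Phi_{K-X}$.
If $\om(K)=\om(X)$, resonance requires $K_3=X_3$.
Then $\ka(K)=\ka(X)$ and \eqref{curlid} vanishes.
The other pairs are complex conjugates of these.
Since $\cS$ is closed, $B_R(U,U)$ is again of the form \eqref{ansatz} and is a sum over the triads \eqref{stage}.

Fix such a triad $(K;X,Y)$ and put
\[ G:=\big(\ka(X)-\ka(Y)\big)\det\big(\be(X),\be(Y),\overline{\be(K)}\big). \]
The relation $K_3=X_3+Y_3$ reads $c\,\ka(K)=\om(X)\ka(X)+\om(Y)\ka(Y)$.
Hence
\[ \frac{\ka(K)-\ka(Y)}{\om(X)}=\frac{\ka(X)-\ka(K)}{\om(Y)}=\frac{\ka(X)-\ka(Y)}c. \]
By \eqref{curlid}, the contributions of the triad to $\dot\zeta_K$, $\dot\zeta_X$, $\dot\zeta_Y$ are therefore
\begin{equation}\label{threewave}
-G\zeta_X\zeta_Y,\qquad\frac{\om(X)}c\,\overline G\zeta_K\overline{\zeta_Y},\qquad\frac{\om(Y)}c\,\overline G\zeta_K\overline{\zeta_X}.
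\end{equation}
Let $\bn$ be a unit vector orthogonal to $X$ and $Y$.
Up to phases, $\be(k)=2^{-1/2}(\bn+ik\times\bn/\ka(k))$ for $k=K,X,Y$.
With this choice the determinant equals
\[ -\frac{\det(X,Y,\bn)}{2\sqrt2}\cdot\frac{\ka(K)+\ka(X)+\ka(Y)}{\ka(K)\ka(X)\ka(Y)}. \]
Thus $c^{-1}\sqrt{\om(X)\om(Y)}\,|G|$ is the strength \eqref{strength}.

We choose the phases stage by stage.
Suppose $\be(\pm K_j)$ are fixed, and take any $\be(X_{j,1})$, $\be(X_{j,2})$.
Choose $\be(Y_{j,1})$, $\be(Y_{j,2})$ so that $G\ge0$ for the first two triads in \eqref{stage}.
Then choose $\be(\pm K_{j+1})$ so that $G\le0$ for the last two.
For real coefficients, the sum of the terms \eqref{threewave} is now exactly \eqref{ODE}.
\end{proof}

\bigskip
\section{A priori estimates and blow-up for the ladder system}\label{sec:ODE}

In this section we prove Proposition~\ref{prop:ODE}.
We write $\eta=\de^2$ with $\de>0$ small.
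Until the end of Section~\ref{subsec:angles}, the constants $C$ and those implied by $O(\cdot)$ are absolute.

Because the data are smooth, the daughters of stage $j+1$ need a long time to grow.
So stage $j$ must create the next pump and then come to rest.
It does so if its two decays are synchronized.
This synchronization is unstable, and we shall impose it on all stages at once by Brouwer's theorem.

\subsection{Polar variables}
The system \eqref{ODE} conserves $|x_j|^2-|y_j|^2$.
We look for solutions of the form
\[ x_j=R_j(\cos\vartheta_j,\sin\vartheta_j),\qquad y_j=R_j(\sin\vartheta_j',\cos\vartheta_j'), \]
and put $\psi_j:=\vartheta_j-\vartheta_j'$, $\phi_j:=\frac\pi2-\vartheta_j-\vartheta_j'$ and $\rho_j:=\frac12(\Ga_j'R_j)^2$.
Then
\begin{align*}
x_{j,1}y_{j,1}&=\tfrac12R_j^2(\cos\phi_j-\sin\psi_j),&x_{j,1}y_{j,2}&=\tfrac12R_j^2(\cos\psi_j+\sin\phi_j),\\
x_{j,2}y_{j,2}&=\tfrac12R_j^2(\cos\phi_j+\sin\psi_j),&x_{j,2}y_{j,1}&=\tfrac12R_j^2(\cos\psi_j-\sin\phi_j).
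\end{align*}
Define $p_j,q_j,P_j,Q_j,P_j',Q_j'$ by
\[ \Ga_jz_j=(p_j-q_j,\,p_j+q_j),\qquad M_j=\begin{pmatrix}P_j-Q_j&-P_j'+Q_j'\\-P_j'-Q_j'&P_j+Q_j\end{pmatrix}. \]
Then $x_j\cdot M_jy_j=R_j^2h_j$, where
\begin{equation}\label{h}
h_j=P_j\cos\phi_j+Q_j'\sin\phi_j-P_j'\cos\psi_j+Q_j\sin\psi_j.
\end{equation}
Since $(\dot x_j,\dot y_j)$ is the gradient of $x_j\cdot M_jy_j$, the first line of \eqref{ODE} becomes
\begin{align}
\dot\rho_j&=2h_j\rho_j,\label{eq:rho}\\
\dot\phi_j&=-2P_j\sin\phi_j+2Q_j'\cos\phi_j,\label{eq:phi}\\
\dot\psi_j&=2P_j'\sin\psi_j+2Q_j\cos\psi_j.\label{eq:psi}
\end{align}
By \eqref{adm1}, the equations for $z_j$ have the form
\begin{equation}\label{eq:pq}
\begin{aligned}
\dot p_j&=g_{j-1}\rho_{j-1}\cos\psi_{j-1}-\theta_j\rho_j\cos\phi_j+O\big(\eta(\rho_{j-1}+\rho_j)\big),\\
\dot q_j&=-g_{j-1}\rho_{j-1}\sin\phi_{j-1}-\theta_j\rho_j\sin\psi_j+O\big(\eta(\rho_{j-1}+\rho_j)\big),
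\end{aligned}
\end{equation}
and we have
\begin{equation}\label{PQ}
\begin{aligned}
(P_j,Q_j)&=(p_j,q_j)+O\big(\eta|(p_j,q_j)|\big),\\
g_j(P_j',Q_j')&=(p_{j+1},q_{j+1})+O\big(\eta|(p_{j+1},q_{j+1})|\big).
\end{aligned}
\end{equation}
When the pumps are positive, $\phi_j=0$ is stable and $\psi_j=0$ is unstable.

\subsection{A modified system}
Fix an integer $J$ and keep only the stages $0\le j\le J$; that is, let $\rho_j\equiv0$ for $j>J$.
With a large constant $L$, put $L_j:=L(j+1)^2$ and prescribe
\[ (p_0,q_0)(0)=(1,0),\quad z_{j+1}(0)=0,\quad\rho_j(0)=e^{-L_j},\quad\phi_j(0)=0\qquad(0\le j\le J). \]
The values $\psi_j(0)\in\R$ are left free.
Introduce the nondecreasing functions
\[ s_j(t):=\int_0^t\rho_j\,dt',\qquad W_0:=1,\qquad W_j:=\max\{1,\,g_{j-1}s_{j-1}\}. \]
Let $\chi:\R\to[0,1]$ be Lipschitz, with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$.
Let $[\psi]_\de$ be the point of $[-\de,\de]$ nearest to $\psi$, and set
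\[ \tpsi_j:=\psi_j+\chi\Big(\frac{s_j}{\eta W_j}\Big)\big([\psi_j]_\de-\psi_j\big). \]
The \emph{modified system} is obtained by replacing every $\psi_j$ with $\tpsi_j$ in \eqref{h} and in the equations for the pumps.
Equation \eqref{eq:psi} is unchanged.
With the $s_j$ as additional unknowns, this is a locally Lipschitz system of ODEs.

Starting from $T_{-1}:=0$, define recursively
\[ \La_j:=W_j(T_{j-1}),\qquad T_j:=\inf\big\{t\ge T_{j-1}\,\big|\,s_j(t)\ge\La_j,\ \rho_j(t)\le\eta\La_j^2\big\}. \]
If one of these times is not reached, it and all later ones are $+\infty$.

\begin{lem}\label{lem:apriori}
Let $\de$ be sufficiently small, and then $L$ sufficiently large.
For every $J$ and all $\psi_0(0),\dots,\psi_J(0)$, the solution of the modified system exists on $[0,L^2]$, and $T_J<L^2$.
Moreover, for $0\le j\le J$:
\begin{enumerate}
\item[(a)] $(4/3)^j\le\La_j\le3^j$ and $s_j\le3\La_j$.
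\item[(b)] $\rho_j+|p_{j+1}|+|q_{j+1}|\le e^{-L_j/4}$ on $[0,T_{j-1}]$.
\item[(c)] $p_j\ge\La_j/2$ on $[T_{j-1},L^2]$.
\item[(d)] There is $T_j^-\in[T_{j-1},T_j]$ such that $\La_j(T_j-T_j^-)\le C|\log\eta|$, $\tpsi_j=\psi_j$ on $[0,T_j^-]$, and
\[ P_j'\ge s_j-C\eta\La_j,\qquad|Q_j|\le\tfrac14\de s_j+C\eta\La_j\qquad\text{on }[T_j^-,T_j]. \]
\item[(e)] $P_j'\ge\La_j$ and $|Q_j|\le\frac9{20}\de\La_j$ on $[T_j,L^2]$.
\end{enumerate}
\end{lem}

\begin{proof}
We use a continuity argument.
Suppose the solution exists on $[0,T]$, where $T\le L^2$, and that on this interval, for all $j\le J$,
\begin{equation}\label{boot}
\begin{aligned}
\rho_j&\le e^{-L_j/2}&&\text{for }t\le T_{j-1},\\
s_j&\le3\La_j&&\text{for }t\ge T_{j-1},\\
s_j-s_j(T_j)&\le4\eta\La_j&&\text{for }t\ge T_j.
\end{aligned}
\end{equation}
This holds for small $T$.
It bounds the pumps, by \eqref{eq:pq}, so the solution can be continued as long as it holds.
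We shall show that all the inequalities \eqref{boot} are strict, which allows us to take $T=L^2$.
Below, all times are restricted to $[0,T]$.

We begin with some direct consequences of \eqref{boot}.
For $t\le T_{j-1}$,
\begin{equation}\label{dormant}
s_j\le L^2e^{-L_j/2}\le e^{-L_j/3},\qquad|p_{j+1}|+|q_{j+1}|\le C(s_j+s_{j+1})\le Ce^{-L_j/3},
\end{equation}
which gives (b).
The numbers $\La_j$ are at least $1$ and satisfy $\La_j/\sqrt2\le\La_{j+1}\le3\La_j$.
For $t\ge T_{j-1}$ we have $\La_j\le W_j\le2\La_j$.
Hence $|\tpsi_j|\le\de$ once $s_j\ge2\eta\La_j$, and
\begin{equation}\label{angleint}
\int_0^t(1-\cos\tpsi_j)\,ds_j\le C\eta\La_j,\qquad\int_0^t|\sin\tpsi_j|\,ds_j\le\de s_j+2\eta\La_j.
\end{equation}

Put $\bar s_j:=2/(1+\theta_j)$.
In Steps 1 and 2 we prove by induction on $j$ that
\begin{gather}
\int_0^ts_j\,dt'\le C|\log\eta|,\qquad|\phi_j(t)|\le C\eta\qquad\text{for }t\le T_j,\label{ind1}\\
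\La_{j+1}=g_js_j(T_j)=\big(g_j\bar s_j+O(\eta)\big)\La_j\ge\tfrac43\La_j\qquad\text{if }T_j\le T.\label{ind2}
\end{gather}

\emph{Step 1: $t\le T_{j-1}$.}
For $j\ge1$ we have $|p_j|+|q_j|\le C(s_{j-1}+s_j)$.
So $\int_0^t(|p_j|+|q_j|)\,dt'\le C|\log\eta|$ by \eqref{ind1} for $j-1$ and \eqref{dormant}.
Equations \eqref{eq:rho} and \eqref{eq:phi} and Gronwall's inequality give
\begin{equation}\label{seed}
|\log\rho_j+L_j|\le C|\log\eta|,\qquad|\phi_j|\le\eta^{-C}L^2e^{-L_j/3}\le\eta
\end{equation}
for large $L$.
For $j=0$ this is trivial.
Thus the first inequality in \eqref{boot} is strict.

\emph{Step 2: $T_{j-1}\le t\le T_j$.}
We integrate \eqref{eq:pq}, using \eqref{boot}, \eqref{angleint} and the induction hypothesis.
For all $t\ge T_{j-1}$, including $t\ge T_j$, we obtain
\begin{equation}\label{input}
p_j=\La_j-\theta_j\int_0^t\cos\phi_j\,ds_j+O(\eta\La_j),\qquad|q_j|\le\theta_j\de s_j+C\eta\La_j.
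\end{equation}
The first formula does not use \eqref{ind1}.

For the rest of this step we drop the index $j$ and normalize $\La_j=1$.
This means that we multiply time by $\La_j$, divide $s,h,P,Q,P',Q'$ by $\La_j$, and divide $\rho$ by $\La_j^2$.
Since $s_{j+1}\le\eta$ by \eqref{dormant}, equations \eqref{eq:pq}, \eqref{PQ} and \eqref{angleint} give
\begin{equation}\label{output}
P'=s+O(\eta),\qquad Q'=-\int_0^t\sin\phi\,ds+O(\eta).
\end{equation}
The first formula in \eqref{input}, with $\theta\le\frac14$ and $s\le3$, gives $P\ge\frac15$.
By \eqref{eq:phi}, $|\phi|$ stays below $\pi/2$ and decreases whenever $\tan|\phi|>5|Q'|$.
So the running maximum $\phi^*$ of $|\phi|$ satisfies $\phi^*\le C\eta+5\int\phi^*\,ds$.
As $s\le3$, Gronwall's inequality yields
\[ |\phi|+|Q'|\le C\eta. \]
This constant does not involve the constant in \eqref{ind1} for $j-1$, so the constants do not grow with $j$.

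Now either $s\le2\eta$ and $P',Q=O(\eta)$, or $|\tpsi|\le\de$ and $Q=O(\de)$.
In both cases \eqref{h} becomes
\[ h=1-(1+\theta)s+O(\eta). \]
Let $s^0$ and $\rho^0$ be the values at $T_{j-1}$.
By \eqref{dormant}, \eqref{seed} and $1\le\La_j\le3^j$, we have $s^0\le e^{-L_j/3}$ and $e^{-2L_j}\le\rho^0\le\eta$.
Since $d\rho=2h\,ds$,
\begin{equation}\label{logistic}
\dot s=\rho=\rho^0+(s-s^0)\big(2-(1+\theta)s+O(\eta)\big).
\end{equation}
As $\rho>0$, it follows that $s\le\bar s_j+C\eta$.
Together with the third line of \eqref{boot}, this gives, in the original variables,
\begin{equation}\label{smax}
s_j\le(\bar s_j+C\eta)\La_j\qquad\text{for all }t\ge T_{j-1}.
\end{equation}
Thus the second inequality in \eqref{boot} is strict.

While $s\le1$, \eqref{logistic} gives $\dot s\ge\rho^0+\frac12(s-s^0)$.
So this phase lasts at most $CL_j$, its contribution to $\int s\,dt$ is at most $C$, and its part with $s\ge\eta/2$ lasts at most $C|\log\eta|$.
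When $s\ge1$, we have $\rho=(1+\theta)s(\bar s_j-s)+O(\eta)$, and $\rho\ge\eta$ until $T_j$.
Hence $\dot s\ge C^{-1}(|\bar s_j-s|+\eta)$, and this phase lasts at most $C|\log\eta|$.
At $T_j$ we have $s=\bar s_j+O(\eta)$.
By \eqref{adm2}, $g_j\bar s_j$ equals $\sqrt2+O(\eta)$ or $\frac85$.
This proves \eqref{ind1} and \eqref{ind2}.

Let $T_j^-$ be the time at which $s_j=\eta\La_j/2$.
Before it, $s_j\le\eta W_j/2$ and so $\tpsi_j=\psi_j$.
The rest of (d) follows from \eqref{input} and \eqref{output}.
We have also shown that the whole of Step 2 lasts at most $CL_j/\La_j$ in the original time.

\emph{Step 3: $t\ge T_j$.}
The estimates \eqref{input} and \eqref{smax} are now available for every index, including $J+1$, where $s_{J+1}=0$.
Since $\theta_j\bar s_j\le\frac25$, they give (c).
With \eqref{PQ} and \eqref{ind2} they also give, for $t\ge T_j$,
\begin{gather*}
0\le P_j\le(1+C\eta)\La_j,\qquad|Q_j|\le\big(\tfrac25\de+C\eta\big)\La_j,\qquad|Q_j'|\le C\de\La_j,\\
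P_j'\ge\big(\bar s_j(1-\theta_{j+1}\bar s_{j+1})-C\eta\big)\La_j\ge\big(\tfrac65-C\eta\big)\La_j.
\end{gather*}
Here we used that $\bar s_j(1-\theta_{j+1}\bar s_{j+1})$ equals $\frac65+O(\eta)$ for even $j$ and $\frac85+O(\eta)$ for odd $j$.
This proves (e).
Since $|\tpsi_j|\le\de$, we also get $h_j\le(-\frac15+C\de)\La_j\le-\frac16\La_j$.
Therefore $\rho_j\le\eta\La_j^2e^{-\La_j(t-T_j)/3}$ and $s_j-s_j(T_j)\le3\eta\La_j$.
The third inequality in \eqref{boot} is strict as well.

We may thus take $T=L^2$.
Since $\sum_jCL_j/\La_j\le CL\sum_j(j+1)^2(3/4)^j<L^2$, all the times $T_0,\dots,T_J$ are reached before $L^2$.
\end{proof}

\subsection{Choice of the initial angles}\label{subsec:angles}

\begin{lem}\label{lem:shoot}
For every $J$ one can choose $\psi_0(0),\dots,\psi_J(0)$ so that $\tpsi_j=\psi_j$ on $[0,L^2]$ for all $j\le J$.
\end{lem}

\begin{proof}
Write $\psi=(\psi_0,\dots,\psi_J)$.
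The map $\psi(0)\mapsto\psi(0)-\psi(L^2)$ is continuous on $\R^{J+1}$.
It is bounded, by \eqref{eq:psi}, \eqref{eq:pq} and Lemma~\ref{lem:apriori}(a).
By Brouwer's theorem it has a fixed point, and for this choice $\psi(L^2)=0$.

We follow $\psi_j$ backward in time.
On $[T_j,L^2]$, (e) and \eqref{eq:psi} give $\frac d{dt}|\psi_j|>0$ whenever $|\psi_j|=\de/2$.
Hence $|\psi_j|\le\de/2$ on this interval.
On $[T_j^-,T_j]$, whenever $\de/2\le|\psi_j|\le\de$, (d) gives
\[ \frac d{dt}|\psi_j|\ge2s_j\Big(\sin\frac\de2-\frac\de4\Big)-C\eta\La_j\ge-C\eta\La_j. \]
So $|\psi_j|\le\de/2+C\eta|\log\eta|<\de$ there.
Thus $[\psi_j]_\de=\psi_j$ for $t\ge T_j^-$.
For $t\le T_j^-$ we have $\tpsi_j=\psi_j$ by (d).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:ODE}}
Fix $\de$ and $L\ge8$ as above.
For each $J$, Lemma~\ref{lem:shoot} gives a solution of \eqref{ODE} on $[0,L^2]$ that satisfies Lemma~\ref{lem:apriori}.
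By \eqref{adm2}, the numbers $\Ga_j$ and $\Ga_j'$ are bounded below by $\Ga_0$.
So the conserved quantity $\sum_j(|z_j|^2+R_j^2)$ is bounded uniformly in $J$.
By the Arzel\`a--Ascoli theorem and a diagonal argument, along a subsequence every component converges uniformly on $[0,L^2]$, and every $T_j$ converges.
The limit solves \eqref{ODE}.
The bounds (a), (b), (c) pass to the limit and give \eqref{ODE-small} and \eqref{ODE-large}.
They also give $p_{j+1}(T_{j-1})<\frac12\le p_{j+1}(T_j)$, so the limiting times increase strictly.
Finally, $T_*=\lim T_j\le L^2$.\qed

\bigskip
\section{The key construction of a closed ladder}\label{sec:key}

Here we prove Lemma~\ref{lem:key}.
By scaling we assume $a_3=1$.
Then
\[ b:=a_1^{-2},\qquad d:=a_1^2/a_2^2 \]
are positive rational numbers, both equal to $1$ for the cube.
We call the elements of the $\Q$-span of $\Za$ \emph{rational vectors}.
Their inner products are rational.

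\subsection{A block of four triads}
For $\tau>1$ put $\ell:=(\tau^2-1)/(2\tau)$ and
\begin{equation}\label{f}
\begin{aligned}
f_\tau(\la)&:=\la\ell^2-(1-\la)(\la\tau^2-1)\\
&\phantom{:}=\tau^2\la\Big(\la-\frac34\Big)+1-\frac32\la+\frac\la{4\tau^2}.
\end{aligned}
\end{equation}

\begin{lem}\label{lem:block}
Suppose that $w^2=f_\tau(\la)$ and $r:=\la\tau>1+|w|$.
Let $A,H\in\R^3$ satisfy $A_3>0$, $H_3=0$ and
\begin{equation}\label{fit}
|A|^2=\la\ell^2|H|^2,\qquad A\cdot H=w|H|^2.
\end{equation}
Put $Z:=A-wH$, $A':=r(Z-wH)$ and
\[ X_\pm:=\frac{r+1\mp w}2\big(Z\pm(r-1)H\big),\qquad Y_\pm:=-\frac{r-1\mp w}2\big(Z\pm(r+1)H\big). \]
Then $(A;X_\pm,Y_\pm)$ and $(A';X_\pm,-Y_\mp)$ are triads.
Moreover, $A'=r\sigma A$, where $\sigma$ is the reflection in the plane $H^\perp$, and
\begin{equation}\label{blockdata}
\begin{aligned}
\om(X_\pm)&=\frac{\tau+1}{2\tau}\,\om(A),&\qquad|X_\pm|&=\frac{\tau(r+1\mp w)}{\tau+1}|A|,\\
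\om(Y_\pm)&=\frac{\tau-1}{2\tau}\,\om(A),&\qquad|Y_\pm|&=\frac{\tau(r-1\mp w)}{\tau-1}|A|.
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Comparing coefficients of $Z$ and $H$ gives $X_\pm+Y_\pm=A$ and $X_\pm-Y_\mp=A'$.
By \eqref{fit} we have $Z\perp H$, so $A'=r\sigma A$ and $\om(A')=\om(A)$.
Also $|Z|^2=(1-\la)(\la\tau^2-1)|H|^2$.
The identity
\[ (1-\la)(\la\tau^2-1)+(\la\tau\mp1)^2=\la(\tau\mp1)^2 \]
then shows that
\[ |Z\pm(r-1)H|=\frac{2\tau}{\tau+1}|A|,\qquad|Z\pm(r+1)H|=\frac{2\tau}{\tau-1}|A|. \]
These four vectors have third component $A_3$, and \eqref{blockdata} follows.
The two frequencies in \eqref{blockdata} add up to $\om(A)$.
\end{proof}

\subsection{Two blocks with an integer ratio}
Let $S$ be the set of primes $p$ for which $y_1^2+dy_2^2=-b$ has no solution in $\Q_p$.
It is finite.
From now on $N$ is a large multiple of $4\prod_{p\in S}p$, and $o(\cdot)$, $O(\cdot)$, $\sim$ refer to $N\to\infty$.
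We take
\[ \tau_1:=N^3,\qquad\tau_2:=N, \]
and use the same $\la$ for both blocks, so that $r_1/r_2=N^2$.
Write $\ell_i$ for the corresponding values of $\ell$, and put
\[ \Delta_i:=\la-\frac{w_i^2}{\ell_i^2}=\frac{(1-\la)(\la\tau_i^2-1)}{\ell_i^2}\qquad\text{when }w_i^2=f_{\tau_i}(\la). \]

\begin{lem}\label{lem:elliptic}
For large $N$ there are $\la,w_1,w_2\in\Q$ with $w_i^2=f_{\tau_i}(\la)$ such that:
\begin{enumerate}
\item[(i)] $\la=\frac34+O(N^{-2})$, $w_1\sim N^2/\sqrt8$ and $w_2=O(N^{-1})$;
\item[(ii)] $d\Delta_1$ and $d\Delta_2$ are squares in $\Q_p$ for every $p\in S$;
\item[(iii)] none of $d\Delta_1$, $d\Delta_2$, $\Delta_1\Delta_2$ is a square in $\Q$.
\end{enumerate}
\end{lem}

\begin{proof}
For large $\tau$, the roots of $f_\tau$ satisfy $\la_-(\tau)\sim\frac4{3\tau^2}$ and $\la_+(\tau)-\frac34\sim\frac1{6\tau^2}$.
Hence
\[ 0<\la_-(\tau_1)<\la_-(\tau_2)<\tfrac34<\la_+(\tau_1)<\la_+(\tau_2)<1. \]
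As the four roots are distinct, the two quadrics $w_i^2=f_{\tau_i}(\la)$ meet in a smooth projective curve $\cC$ of genus one.
We take the rational point $(\la,w_1,w_2)=(1,\ell_1,\ell_2)$ as its origin.
The real points lie over the arc of the projective $\la$-line that runs from $\la_+(\tau_2)$ through $\infty$ to $\la_-(\tau_1)$.
There are four sheets, distinguished by the signs of $w_1$ and $w_2$.
At one end of the arc $w_2$ vanishes, and at the other $w_1$ vanishes.
So the sheets join into a single circle $\cC(\R)$.

We claim that $\cC(\Q)$ has a point of infinite order.
The invariant length element on $\cC(\R)$ is $|d\la/(w_1w_2)|$.
For $\la\ge1$ we have $f_{\tau_i}\ge\tau_i^2\la^2/5$.
So the path that starts at the origin and lies over $[1,\infty]$ has length at most $5/(\tau_1\tau_2)$.
Its endpoint $\mathsf P$ is rational, because the leading coefficients $\tau_i^2$ are squares.
On $[\la_+(\tau_2),1]$ we have $f_{\tau_i}\le\tau_i^2(\la-\frac34)$, so the whole circle has length at least $(\log N)/(\tau_1\tau_2)$.
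For large $N$, the distance from $\mathsf P$ to the origin is therefore positive and less than $\frac1{12}$ of the circle.
By Theorem~\ref{thm:Mazur}, $\mathsf P$ has infinite order.

For $p\in S$, the group $\cC(\Q_p)$ has an open subgroup of finite index that is analytically isomorphic to $\Z_p$ \cite[Chapters IV and VII]{Si}.
Let $\mathsf z$ be the additive coordinate on it.
The function $\la-1$ has a simple zero at the origin, since $w_1w_2\ne0$ there.
After shrinking the subgroup, we have on it
\[ \la\in\Z_p,\qquad\la-1\in c_p\,\mathsf z\,(1+4p\Z_p) \]
for some $c_p\in\Q_p^\times$.
Recall that $1+4p\Z_p$ consists of squares.
Replace $\mathsf P$ by a nonzero multiple that lies in these subgroups for all $p\in S$.
Then $\la(m\mathsf P)-1$ has the square class of $mc_p\mathsf z(\mathsf P)$ in $\Q_p$.
By the Chinese remainder theorem, there is an arithmetic progression of integers $m$ for which $d(\la(m\mathsf P)-1)$ is a square in $\Q_p$ for all $p\in S$.
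Since $1-\la\tau_i^2\in1+4p\Z_p$, all these points satisfy (ii).
They are dense in the circle $\cC(\R)$.

The functions $d\Delta_1$ and $d\Delta_2$ have simple zeros on $\cC$ over $\la=1$, and $\Delta_1\Delta_2$ has simple zeros over $\la=\tau_1^{-2}$.
Indeed, $w_1w_2\ne0$ at both values of $\la$.
Adjoining the square root of any of these functions gives a ramified double cover of $\cC$, which has genus at least two.
By Theorem~\ref{thm:Faltings}, (iii) fails at only finitely many rational points.

We can thus satisfy (ii) and (iii) in the nonempty open set where $\frac34<\la<1$, $w_1>0$ and $0<w_2<1/N$.
There \eqref{f} with $\tau=N$ gives first $\la=\frac34+O(N^{-2})$ and then $N^2\la(\la-\frac34)\to\frac18$.
With $\tau=N^3$ it gives $w_1^2\sim N^4/8$.
\end{proof}

\subsection{Placing both blocks in the lattice}

\begin{lem}\label{lem:chatelet}
Let $N$ be large and let $\la,w_1,w_2$ be as in Lemma~\ref{lem:elliptic}.
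There are a rational vector $A$ with $A_3>0$ and $\frac45<\om(A)^2<\frac9{10}$, and horizontal rational vectors $H_1,H_2$, such that
\[ |A|^2=\la\ell_i^2|H_i|^2,\qquad A\cdot H_i=w_i|H_i|^2\qquad(i=1,2). \]
\end{lem}

\begin{proof}
Consider the Ch\^atelet surface
\begin{equation}\label{chatelet}
y_1^2+dy_2^2=bd\,F(u),\qquad F(u):=4d\Delta_1u^2-(du^2+\Delta_1-\Delta_2)^2.
\end{equation}
The roots of $F$ are $(\pm\sqrt{d\Delta_1}\pm\sqrt{d\Delta_2})/d$.
By Lemma~\ref{lem:elliptic}(iii), $F$ is irreducible over $\Q$.
For $u\ne0$, define $v_1,v_2$ by $v_1+v_2=u$ and $v_1-v_2=(\Delta_1-\Delta_2)/(du)$.
Then
\begin{equation}\label{Theta}
\Theta:=\frac{F(u)}{4du^2}=\Delta_1-dv_1^2=\Delta_2-dv_2^2.
\end{equation}

We check that \eqref{chatelet} is solvable in every completion of $\Q$.
If $p\in S$, then $F$ has a root in $\Q_p$ by Lemma~\ref{lem:elliptic}(ii), and we take $y_1=y_2=0$.
If $p\notin S$, take $u$ large in $\Q_p$.
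Then $bdF(u)$ is $-bd$ times a square.
The form $y_1^2+dy_2^2$ is multiplicative and represents both $-b$ and $d$, so it represents $bdF(u)$.
Over $\R$ we have $\Delta_i=\la+O(N^{-2})$, so there are $v_1,v_2>0$ with $\Delta_i-dv_i^2=\frac{17}{20}\la$.
Then $u=v_1+v_2$ gives a real solution with $\Theta=\frac{17}{20}\la$.

By Theorem~\ref{thm:CSS}, \eqref{chatelet} has a rational solution with $u\ne0$ and $\frac45<\Theta/\la<\frac9{10}$.
The number $\zeta:=(y_1+\sqrt{-d}\,y_2)/(2du)$ satisfies $|\zeta|^2=b\Theta$.
By \eqref{Theta}, the numbers $\zeta_i:=w_i/\ell_i+\sqrt{-d}\,v_i$ satisfy $|\zeta_1|^2=|\zeta_2|^2=\la-\Theta$.

Identify the horizontal plane with $\mathbb C$.
The horizontal rational vectors then form the set $\sqrt b\,\Q(\sqrt{-d})$.
Define $A=(A^h,A_3)$ and $H_i$ by
\[ A^h:=\sqrt b\,\zeta\zeta_1,\qquad A_3:=b\Theta,\qquad H_i:=\frac{A^h}{\ell_i\zeta_i}. \]
These vectors are rational.
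We have $\ell_i^2|H_i|^2=b^2\Theta$, $|A|^2=\la b^2\Theta$ and $\om(A)^2=\Theta/\la$.
Finally, $A\cdot H_i=\mathrm{Re}(\ell_i\zeta_i)|H_i|^2=w_i|H_i|^2$.
\end{proof}

\subsection{The ladder and its strengths}\label{subsec:ladder}
For $i=1,2$ we have $r_i:=\la\tau_i\to\infty$ and $w_i/r_i=O(1/N)$.
So Lemma~\ref{lem:block} applies to $A$ and $H_i$.
It gives rational vectors $X^{(i)}_\pm$, $Y^{(i)}_\pm$ and a reflection $\sigma_i$.
Let $H_0\ne0$ be a horizontal rational vector orthogonal to $A$, and let $\sigma_0$ be the reflection in $H_0^\perp$.
The three reflections preserve rational vectors, triads and strengths.
With $\Xi:=N^2\sigma_1\sigma_2$, define
\begin{gather*}
K_0:=A,\qquad K_1:=r_1\sigma_1A=\Xi(r_2\sigma_2A),\qquad K_2:=\Xi A,\\
(X_{0,1},X_{0,2},Y_{0,1},Y_{0,2}):=\big(X^{(1)}_+,\,-X^{(1)}_-,\,Y^{(1)}_+,\,-Y^{(1)}_-\big),\\
(X_{1,1},X_{1,2},Y_{1,1},Y_{1,2}):=\big(\Xi X^{(2)}_+,\,-\Xi X^{(2)}_-,\,-\Xi Y^{(2)}_-,\,\Xi Y^{(2)}_+\big).
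\end{gather*}
By Lemma~\ref{lem:block}, the triples \eqref{stage} are triads for $j=0,1$.
Stage $0$ runs through the first block upward, and stage $1$ runs through a copy of the second block downward.

Let stage $j+2$ be the image of stage $j$ under $\Xi\sigma_0$.
This is consistent, since $\Xi\sigma_0K_0=K_2$.
A product of three reflections of the horizontal plane is a reflection, so
\[ (\Xi\sigma_0)^2=N^4\,\mathrm{Id}. \]
Every vector of the family is therefore an integer multiple of one of finitely many rational vectors.
After multiplying $A,H_1,H_2$ by a suitable positive integer, the whole family lies in $\Za$.

We record its geometry.
Put $c:=\om(A)$, $\bn:=A/|A|$ and $\bn':=H_0/|H_0|$.
All error terms below are uniform in the stage, by self-similarity.
We have $A\cdot H_i=O(|A||H_i|/N)$ and $|A^h|^2\ge|A|^2/10$.
Hence $H_i/|H_i|=\pm\bn'+O(1/N)$ and $\sigma_i=\sigma_0+O(1/N)$.
In both blocks, $Z/|Z|=\bn+O(1/N)$ and $(r\pm1)|H|/|Z|=\sqrt3+O(1/N)$.
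We conclude:
\begin{itemize}
\item[(G1)] Pumps have frequency $c$ and direction $\pm\bn+O(1/N)$.
Their lengths are $|K_{2k}|=N^{2k}|A|$ and $|K_{2k+1}|=\la N^{2k+3}|A|$.
Any two of these lengths differ by a factor of at least $N/2$.
\item[(G2)] Daughters have frequency $\frac c2+O(1/N)$ and direction $\pm\frac12\bn\pm\frac{\sqrt3}2\bn'+O(1/N)$.
We call these two signs the \emph{vertical} and the \emph{horizontal} sign.
In each stage all four pairs of signs occur; the two $X$'s have one horizontal sign and the two $Y$'s have the other.
\item[(G3)] The eight daughters of the stages $2k$ and $2k+1$ have length $(1+O(1/N))|K_{2k+1}|$.
We call them the \emph{cluster} of $K_{2k+1}$.
\end{itemize}

Next we compute the strengths in a block.
From \eqref{blockdata},
\[ |X_\pm|-|Y_\pm|=\frac{\tau-r\pm w}\ell|A|\sim\frac{|A|}2,\qquad|X_\pm|-|Y_\mp|=\frac\tau\ell(1-\la\mp w)|A|, \]
and $\tau/\ell\to2$.
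For all four triads the first factor in \eqref{strength} tends to $1/(4\sqrt2)$.
The last factor is asymptotic to $\sqrt3/(2r|A|)$, because $|X\times Y|=|K\times X|$.
For $(A;X_\pm,Y_\pm)$ the two middle factors are
\[ |X_\pm|+|Y_\pm|\sim2r|A|,\qquad|A|+|X_\pm|-|Y_\pm|\sim\tfrac32|A|. \]
For $(A';X_\pm,-Y_\mp)$ they are
\[ \big||X_\pm|-|Y_\mp|\big|\sim2|1-\la\mp w||A|,\qquad|A'|+|X_\pm|+|Y_\mp|\sim3r|A|. \]
With $\Ga:=\frac{3\sqrt3}{8\sqrt2}|A|$, the strengths are thus asymptotic to $\Ga$ and to $2|1-\la\mp w|\Ga$, respectively.
By Lemma~\ref{lem:elliptic}(i), the latter is asymptotic to $N^2\Ga/\sqrt2$ in the first block and to $\Ga/2$ in the second.
Strength is homogeneous of degree one.
So for large $N$ the conditions \eqref{adm1} and \eqref{adm2} hold with
\[ \Ga_{2k}=N^{2k}\Ga,\quad\Ga_{2k}'=\frac{N^{2k+2}}{\sqrt2}\Ga,\quad\Ga_{2k+1}=\frac{N^{2k+2}}2\Ga,\quad\Ga_{2k+1}'=N^{2k+2}\Ga. \]
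The size bounds in Lemma~\ref{lem:key} follow from (G1) and (G3).

\subsection{Absence of other resonances}
It remains to show that, for large $N$, the vectors are distinct and the ladder is closed.
Two vectors $X,Y$ belong to a common triad only if $X\ne Y$ and
\[ \om(X+Y)=\om(X)+\om(Y)\qquad\text{or}\qquad\om(X-Y)=|\om(X)-\om(Y)|\ne0. \]
We call these the \emph{sum} and the \emph{difference} relation.
Either one determines the triad.
Since $\frac32c>\frac43$ and $\om\le1$, a pump never occurs in a sum relation.
Two pumps have equal frequencies and satisfy no difference relation.
Three cases remain.
We use that $\om(k)=c|k\cdot\bn|/|k|$ on the plane spanned by $\bn$ and $\bn'$.

\smallskip
(I) \emph{A pump $K$ and a daughter $X$.}
The difference relation reads $\om(K-X)=c-\om(X)=\frac c2+o(1)$.
Put $x:=|K|/|X|$ and $\varsigma:=\sgn(K_3X_3)$.
By (G1) and (G3), one of $1/x$, $x-1$, $x$ is $O(1/N)$.

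If $1/x=O(1/N)$, then $\om(K-X)=c+o(1)$ and the relation fails.

If $x=1+O(1/N)$, then $X$ lies in the cluster of $\pm K$.
For $\varsigma=1$ the pair belongs to a triad \eqref{stage}.
For $\varsigma=-1$ we have $\om(K-X)=\frac{\sqrt3}2c+o(1)$ and the relation fails.

If $x=O(1/N)$, then
\[ |K_3-X_3|=|X|\big(\om(X)-\varsigma cx\big),\qquad|K-X|=|X|\big(1-\tfrac12\varsigma x+o(x)\big). \]
The relation becomes $2\om(X)-c=(\frac34+o(1))\varsigma cx$.
For given $X$ this determines $\varsigma$, and it determines $x$ up to a factor $1+o(1)$.
By (G1), at most one pump with $x=O(1/N)$ satisfies it.
Of the two triads \eqref{stage} that contain $X$, the one with the shorter pump supplies this solution.

\smallskip
(II) \emph{Two daughters in different clusters.}
Here $\om(X\pm Y)=\frac c2+o(1)$, and both relations fail.

\smallskip
(III) \emph{Two daughters in the cluster of $K=K_{2k+1}$.}
Normalize $|K|=1$ and put $\e:=1/(3N)$.
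By \eqref{blockdata} and Lemma~\ref{lem:elliptic}(i), each daughter $X$ satisfies, up to errors $o(\e)$,
\[ \om(X)=c\big(\tfrac12+\mu_X\e\big),\qquad|X|=1+\beta_X\e,\qquad|X_3|=c\big(\tfrac12+\xi_X\e\big), \]
where $\xi_X=\mu_X+\frac12\beta_X$ and
\begin{equation}\label{table}
(\mu_X,\beta_X,\xi_X)=\begin{cases}\pm\big(0,\sqrt2,\frac1{\sqrt2}\big)&\text{in stage }2k,\\[2pt]\pm\big(\frac32,1,2\big)&\text{in stage }2k+1.\end{cases}
\end{equation}
Together with (G1)--(G3), this shows that all vectors of the ladder are distinct.
The two daughters of one stage that have the same vertical sign add up to $\pm K$, and they carry opposite signs in \eqref{table}.
By the law of cosines,
\begin{equation}\label{cosine}
|X\cdot K|=\tfrac12+2\beta_X\e+o(\e).
\end{equation}

Suppose that $X,Y$ satisfy the difference relation.
Then $\om(X-Y)=O(\e)$.
By (G2) the vertical signs agree, and $|X-Y|$ is $o(1)$ or $\sqrt3+o(1)$.
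The relation gives
\[ |\xi_X-\xi_Y|=|\mu_X-\mu_Y|\,|X-Y|+o(1). \]
By \eqref{table}, the pair $(|\xi_X-\xi_Y|,|\mu_X-\mu_Y|)$ is one of
\[ (\sqrt2,\,0),\qquad(4,\,3),\qquad\big(2\pm\tfrac1{\sqrt2},\,\tfrac32\big). \]
In none of these is the first entry equal to $0$ or to $\sqrt3$ times the second.
So there is no difference relation.

Suppose that $X,Y$ satisfy the sum relation.
Then $\om(X+Y)=c+o(1)$, so by (G2) the horizontal signs are opposite.
If $X$ and $Y$ lie in the same stage, they form one of the triads \eqref{stage}.
Assume that they lie in different stages.

If their vertical signs agree, then $X+Y=\pm K+O(\e)$, and so $|X+Y|=|(X+Y)\cdot K|+O(\e^2)$.
By \eqref{cosine},
\[ \om(X+Y)-\om(X)-\om(Y)=-\tfrac32c(\beta_X+\beta_Y)\e+o(\e). \]
This is not zero, since $\beta_X+\beta_Y=\pm\sqrt2\pm1$.

If their vertical signs are opposite, we use the vector $e_3-cK$, whose length is $\sqrt{1-c^2}\le c/2$.
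By \eqref{table}, $\xi-2\beta$ equals $\pm3/\sqrt2$ in stage $2k$ and $0$ in stage $2k+1$.
Hence, by \eqref{cosine},
\[ \frac c2|X+Y|\ge\big|(e_3-cK)\cdot(X+Y)\big|=\frac3{\sqrt2}c\e+o(\e). \]
On the other hand, $|X_3+Y_3|\le(2+\frac1{\sqrt2})c\e+o(\e)$.
So $\om(X+Y)\le\frac23c$ for large $N$, a contradiction.

The ladder is therefore closed, and the proof of Lemma~\ref{lem:key} is complete.\qed

\bigskip
\section{Fast rotation limit and conclusion}\label{sec:conclusion}

The following convergence result is a standard application of the filtering method; cf.\ \cite{Sc,BMN1}.
We give the short proof in order to include vanishing viscosity.

\begin{lem}\label{lem:conv}
Let $U$ be a smooth solution of \eqref{limit} on $[0,T]$.
It is the only solution in $C([0,T];H^3)$ with datum $u_0$.
If $|\Om_n|\to\infty$ and $0\le\nu_n\to0$, then for large $n$ the corresponding solutions $u_n$ of \eqref{NSC} are smooth on $[0,T]$, and $\cL(-\Om_nt)u_n\to U$ in $C([0,T];H^3)$.
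\end{lem}

\begin{proof}
We have $\langle B(\tau;f,g),g\rangle_{L^2}=0$ and $\|B(\tau;f,g)\|_{L^2}\le C\|f\|_{L^2}\|g\|_{H^3}$, uniformly in $\tau$.
Both properties pass to the average $B_R$.
The $L^2$ energy estimate for a difference of solutions then gives uniqueness.

The Coriolis term is skew-symmetric in every $H^s$, and the dissipation has a good sign.
So the usual energy estimate
\[ \frac d{dt}\|u_n\|_{H^s}\le C_s\|u_n\|_{H^3}\|u_n\|_{H^s},\qquad s\ge3, \]
holds uniformly in $n$, and $u_n$ stays smooth while its $H^3$ norm is bounded.
Let $E:=1+\max_{[0,T]}\|U\|_{H^3}$, and let $t_n\le T$ be the largest time such that $\|u_n\|_{H^3}\le E$ on $[0,t_n]$.
Put $v_n:=\cL(-\Om_nt)u_n$ on $[0,t_n]$, and extend it as a constant to $[t_n,T]$.
Then $v_n$ is bounded in $H^4$, and $\partial_tv_n$ is bounded in $H^2$ by \eqref{filtered}.
So any subsequence has a further subsequence with $v_n\to v$ in $C([0,T];H^3)$ and $t_n\to t_\infty$.

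Each Fourier coefficient of $B(\tau;v(t),v(t))$ is an absolutely convergent sum of exponentials in $\tau$.
By the Riemann--Lebesgue lemma and dominated convergence, we may pass to the limit in the time-integrated form of \eqref{filtered}.
Thus $v$ solves \eqref{limit} on $[0,t_\infty]$, and $v=U$ there.
In particular, $\|u_n(t_n)\|_{H^3}\to\|U(t_\infty)\|_{H^3}<E$.
This forces $t_n=T$ for large $n$.
Since the subsequence was arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\eta$ from Proposition~\ref{prop:ODE} and a ladder from Lemma~\ref{lem:key}.
Let $U$ be the field \eqref{ansatz} associated with the solution in Proposition~\ref{prop:ODE}, and put $u_0:=U(0)$.
The wave vectors of stage $j$ have length at most $C^{j+1}$.
By \eqref{ODE-small}, the coefficients of $U$ therefore decay faster than any power, uniformly on each interval $[0,T_j]$.
By Lemmas~\ref{lem:reduction} and \ref{lem:conv}, $U$ is the unique smooth solution of \eqref{limit} on $[0,T_*)$.
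Orthogonality, the bound $\Ga_j\le C|K_j|$ and \eqref{ODE-large} give
\[ \|U(t)\|_{H^1}\gtrsim|K_j||z_j(t)|\gtrsim(4/3)^j,\qquad T_{j-1}\le t<T_*. \]
This proves (i).

Given $M$, choose $T<T_*$ with $\|U(T)\|_{H^1}>M$.
Since $\cL$ is unitary on $H^1$, (ii) follows from Lemma~\ref{lem:conv}.
\end{proof}

\bigskip
\section{Appendix}

We state the three theorems from arithmetic geometry that were used in Section~\ref{sec:key}.

\begin{thm}[Mazur \cite{M}]\label{thm:Mazur}
A rational torsion point of an elliptic curve over $\Q$ has order at most $12$.
\end{thm}

\begin{thm}[Faltings \cite{F}]\label{thm:Faltings}
A smooth projective geometrically irreducible curve over $\Q$ of genus at least two has only finitely many rational points.
\end{thm}

\begin{thm}[Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS}]\label{thm:CSS}
Let $d\in\Q^\times$, and let $G\in\Q[u]$ be irreducible of degree four.
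Then the smooth projective models of the surface $y_1^2+dy_2^2=G(u)$ satisfy the Hasse principle and weak approximation.
\end{thm}

The affine surface in Theorem~\ref{thm:CSS} is smooth, since $G$ has no multiple root.
Hence, if the equation is solvable in $\R$ and in every $\Q_p$, its rational solutions are dense among its real solutions.
This is the form used in Lemma~\ref{lem:chatelet}.

\end{document}
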